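\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ep}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\bu}{\mathbf u}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\negl}{\mathrm{negl}}

\begin{document}
\title[Non-existence of the Vanishing Viscosity Limit]{Non-existence of the Vanishing Viscosity Limit for Compressible Fluid Flow with Smooth Data and Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the vanishing viscosity limit of the unforced compressible Navier-Stokes equations can fail to exist for a fixed smooth initial datum. We consider two-dimensional isentropic flow with pressure $\rho^2$ and constant viscosity $\ep$. We construct a rotationally symmetric datum with $\sqrt{\rho_0},\bu_0\in C_c^\infty$ and two sequences of viscosities tending to zero, along which the densities at a fixed time stay a fixed distance apart. Thus the convergence that holds during the life span of the regular Euler flow cannot be continued to all times in any topology. The datum consists of infinitely many concentric rings that graze one another in succession. Depending on $\ep$, viscosity either keeps the rings apart or starts a cascade of collisions that reaches the largest ring. The main tool is an estimate, uniform in $\ep$, showing that a ring can pass only a small fraction of its relative energy to a thin surface layer.
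\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the inviscid limit of compressible flow with vacuum beyond the first singularity. In the disc $\Omega=\{x\in\mathbb R^2:|x|<4\}$ we consider
\begin{equation}\label{NS}
\begin{cases}
\rho_t+\dv(\rho\bu)=0,\\
(\rho\bu)_t+\dv(\rho\bu\otimes\bu)+\nabla\rho^2=\ep\Delta\bu,
\end{cases}
\end{equation}
with the initial and boundary conditions
\begin{equation}\label{data}
(\rho,\rho\bu)|_{t=-1}=(\rho_0,\rho_0\bu_0),\qquad \bu|_{\partial\Omega}=0.
\end{equation}
Here $\rho\ge0$ is the density and $\bu$ the velocity. The pressure $p=\rho^2$ is that of shallow water and of a planar monatomic gas. The viscous stress is $\ep(\nabla\bu+\nabla\bu^\top-\dv\bu\,\mathbb I_2)$, so the shear viscosity is $\ep$ and the bulk viscosity is zero. For $\ep=0$, \eqref{NS} is the Euler system. The initial time $-1$ is chosen so that the gas will focus at $t=0$.

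Throughout, $C$ and $c$ are positive absolute constants, and $f\lesssim g$ means $f\le Cg$. Any other dependence is displayed.

\subsection{Existence theories with vacuum}

Makino-Ukai-Kawashima \cite{MUK} constructed local regular Euler flows with vacuum when the sound speed and the velocity are smooth. Serre \cite{Serre} obtained global expanding flows by a projective change of variables, which we also use. After a singularity, the energy inequality does not determine the flow, even for Lipschitz or smooth data (Chiodaroli-De Lellis-Kreml \cite{CDK}, Chiodaroli-Kreml-M\'acha-Schwarzacher \cite{CKMS}).

For viscous flow, local strong solutions with vacuum are due to Cho-Choe-Kim \cite{CCK}, and global weak solutions to Lions \cite{Lions}. Symmetric solutions are globally strong in annuli \cite{CK}. Solutions that include the origin are obtained by letting the inner radius tend to zero (Hoff \cite{Hoff}, Jiang-Zhang \cite{JZ}).

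\subsection{The vanishing viscosity limit}

The classical expectation is that the physical Euler flow is the limit of the viscous flows with the same data. Geng-Li-Zhu \cite{GLZ} proved this on a short time interval, for smooth data with vacuum and viscosities proportional to $\rho^\delta$, $\delta>1$. They pointed to the limit of multi-dimensional finite-energy solutions as a further problem. See Chen-Chen-Zhu \cite{CCZ} for other exponents and Hu-Xin-Yuan \cite{HXY} for global expanding flows.

Beyond singularities, Chen-Perepelitsa \cite{CP} proved convergence along subsequences in one dimension. Chen-Wang \cite{CW} did so in spherical symmetry with density-dependent viscosity. Chen-Kang-Vasseur \cite{CKV} identified the limit for one-dimensional data of small variation. These results leave open whether the whole family converges for large smooth data.

Non-convergence for a fixed datum is known for passive scalars in prescribed rough velocity fields \cite{CCS}. At fixed viscosity, Do-Khai \cite{DK} recently obtained non-unique compressible flows from singular data. Hou-Qin-Song-Zhang \cite{HQSZ} obtained non-unique incompressible flows from singular data by a cascade from small to large scales. We know of no earlier example of non-convergence for unforced Navier-Stokes equations with a fixed smooth datum. We give one here.

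\subsection{Lagrangian formulation and main result}

Identify $\mathbb R^2$ with $\mathbb C$ and put $r=|x|$. A rotationally symmetric flow has $\rho=\rho(t,r)$ and $\bu=x\,a(t,r)$ with $a$ complex. Write $u=ra$, so that $\re u$ is the radial velocity and $\im u$ the swirl. Label particles by the mass variable, $dm=\rho r\,dr$, normalized at $r=4$. With $v=1/\rho$, internal energy $e=\rho$ and angular momentum $L=r^2\im a$, system \eqref{NS} becomes
\begin{equation}\label{Lag}
\begin{gathered}
r_t=\re u,\qquad v=rr_m,\qquad a_t+a^2=-\Sigma_m,\qquad \Sigma=p-\ep\rho(r^2a)_m;\\
\text{in particular}\qquad L_t=\ep r^2(\rho L_m)_m=\ep(\rho r^4\im a_m)_m .
\end{gathered}
\end{equation}
In vacuum, $\rho\,\partial_m$ means $r^{-1}\partial_r$. Particles keep their order: $r$ increases with $m$.

\begin{definition}\label{def}
Let $\rho_0$ vanish near the circle $r=r_0$. The \emph{annular solution} is the global strong solution of \eqref{NS}--\eqref{data} in $r_0<r<4$ with $\bu=0$ on both circles. A \emph{symmetric solution} in $\Omega$ is any weak limit of annular solutions along a sequence $r_0\to0$, with $\ep$ fixed.
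\end{definition}

By Lemma \ref{annulus}, symmetric solutions exist for the datum below and are finite-energy weak solutions in all of $\Omega$.

\begin{theorem}[\textbf{Non-existence of the inviscid limit}]\label{main}
There are a rotationally symmetric datum with
\[
\rho_0\ge0,\qquad \sqrt{\rho_0},\ \bu_0\in C_c^\infty(\Omega),
\]
a constant $c_*>0$ and viscosities $\ep_k\to0$ with the following property. For every choice of symmetric solutions $(\rho^{\ep_k},\bu^{\ep_k})$ of \eqref{NS}--\eqref{data},
\begin{equation}\label{sep}
\sup_{\operatorname{Lip}\varphi\le1}\int_\Omega\varphi\,\big(\rho^{\ep_k}-\rho^{\ep_l}\big)(1,x)\,dx\ge c_*
\qquad\text{for all odd $k$ and even $l$}.
\end{equation}
In particular, $\rho^\ep$ has no limit in the sense of distributions as $\ep\to0$.
\end{theorem}

\begin{remark}
The datum satisfies the hypotheses of \cite{MUK}, and it has the regularity required in \cite{GLZ}. Thus a regular Euler flow exists for some time. During that time the viscous flows converge to it, by the relative energy method \cite{FJN}.
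\end{remark}

\begin{remark}
The theorem does not rely on non-uniqueness at fixed viscosity. The separation is proved for the unique annular solutions, for every sufficiently small $r_0$.
\end{remark}

\begin{remark}
The proof uses vacuum, swirl, and the pressure and viscosity laws of \eqref{NS}. It does not cover the degenerate viscosities of \cite{GLZ}, or densities bounded below. We do not claim that the subsequential limits are weak solutions of the Euler equations.
\end{remark}

The gas consists of thin rings whose masses decrease rapidly towards the origin. The rings fall inward, are turned by their swirl, and move out again. Ring $n+1$ then almost touches ring $n$ tangentially at a time $t_n$, where $t_n\downarrow0$. If the lighter ring is slightly too fast, it must be deflected within a short time, and this takes a comparatively large impulse. The impulse makes ring $n$ too fast at its next encounter.

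Viscosity acts during the long infall and changes the trajectories of the rings of mass about $\ep$. For one sequence of viscosities it widens all clearances. For another it makes one clearance negative.

Infinite collision cascades were used for sticky particles by Bressan-Nguyen \cite{BN}. Amplification at grazing is familiar from impact oscillators \cite{Nord}. The difficulty for a gas is that the balances of energy and momentum allow a ring to emit a light, fast spray. Such a spray would act across an open gap and destroy the amplification. Lemma \ref{emit} excludes it.

Section 2 collects basic identities. Section 3 constructs the datum and computes the effect of viscosity. Section 4 proves the estimates that are uniform in the viscosity. Section 5 proves Theorem \ref{main}.

\section{Preliminaries}

The first lemma is classical in substance \cite{KS,CK,Hoff,JZ}. We recall the argument.

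\begin{lemma}\label{annulus}
Annular solutions exist globally, are unique, and are smooth where $\rho>0$. For fixed $\ep$, locally uniformly in $t$,
\begin{equation}\label{wall}
r_0^2\int_{-1}^t\Sigma|_{r=r_0}\,dt'\to0\qquad\text{as }r_0\to0.
\end{equation}
Along a subsequence they converge to a finite-energy weak solution in $\Omega$.
\end{lemma}

\begin{proof}
The boundary conditions give $\int\Sigma\,r\,dr=\int e\,dm$. Hence
\begin{equation}\label{stress}
\tfrac12(16-r_0^2)\Sigma(t,m)=\int e\,dm'+\int k\,(a_t+a^2)\,dm',
\end{equation}
where $2k=16-r(m')^2$ for $m'>m$ and $2k=r_0^2-r(m')^2$ for $m'<m$. So the energy bounds $\int\Sigma\,dt$ along each particle. Since $\re\Sigma=p+\ep(\log\rho)_t$, the ratio $\rho/\rho_0$ is bounded above and below along particles. Testing with $\bu_t$ then gives the usual one-dimensional estimates, and with them existence, uniqueness and regularity.

As $r_0\to0$, $\rho$ is bounded in $L^\infty L^2$ and $\bu$ in $L^2H^1_0$. Thus $\rho|\bu|^2$ is bounded in $L^1L^{3/2}$, and
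\[
\iint\min(1,r_1^2/r^2)|u|^2\,dm\,dt\to0\quad\text{as }r_1\to0,\text{ uniformly in }r_0 .
\]
With \eqref{stress}, this gives \eqref{wall}. Integrating \eqref{stress} over $r<r_1$ shows in the same way that the pressure does not concentrate at the origin. Lions' compactness argument \cite{Lions} applies away from the origin. By symmetry it suffices to use symmetric test fields, and for these \eqref{wall} removes the boundary term.
\end{proof}

The next lemma is the relative energy inequality \cite{FJN} with a weight carried by the particles. It follows from \eqref{Lag} by integration by parts.

\begin{lemma}\label{relen}
Let $U(t,r)$ be a Lipschitz symmetric velocity field vanishing at $r=4$, and put $f=U_t+(\re U)U_r+iU\im U/r$. For Lipschitz $\chi(m)\ge0$,
\begin{equation}\label{rel}
\begin{split}
&\frac d{dt}\int\chi\Big(\frac{|u-U|^2}2+e\Big)dm+\frac\ep2\int\chi\rho r^4|a_m|^2dm\\
&\le-\int\chi\big((u-U)\cdot\nabla U\,(u-U)+e\dv U+f\cdot(u-U)\big)dm
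+C\ep\int\chi|\nabla^\circ U|^2r\,dr\\
&\quad+\int\chi'\Big(rp\re(u-U)-\ep\rho r^3\re\big(\overline{(u-U)}a_m\big)\Big)dm,
\end{split}
\end{equation}
up to the work of the stress at $r=r_0$. Here $\nabla^\circ U$ is the trace-free symmetric gradient.
\end{lemma}

All our fields are of the form $rA(t)$ near the origin. By \eqref{wall}, the work at $r=r_0$ is arbitrarily small once $r_0$ is small in terms of $\ep$. We work with such annular solutions and omit this term.

For $\zeta\notin\mathbb R$, the field $r/(t-\zeta)$ has $f=0$ and $\nabla^\circ U=0$. The next lemma is a direct computation in a frame that follows this field; compare \cite{Serre}.

\begin{lemma}[\textbf{Lens variables}]
Let $\tau=|\im\zeta|$ and $y,\bar m>0$. Put
\[
ds=\frac{\tau\,dt}{|t-\zeta|^2},\qquad z=\frac r{\sqrt y|t-\zeta|},\qquad
A=\frac{|t-\zeta|^2}\tau\Big(a-\frac1{t-\zeta}\Big),\qquad B=zA,\qquad b=\re B.
\]
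Measure mass in units of $\bar m$, and redefine $v=1/\rho=zz_m$, $e=\kappa\rho$, $p=\kappa\rho^2$. Set
\[
\kappa=\frac{\bar m}{y^2\tau^2},\qquad \nu=\frac{\ep|t-\zeta|^2}{\bar m\tau},\qquad \ell=\frac L{y\im\zeta}-1 .
\]
Then $s$ ranges over an interval of length at most $\pi$, $z_s=b$, and for $\pm\im\zeta>0$,
\begin{equation}\label{lens}
\begin{gathered}
A_s=\mp2iA-A^2-p_m+\nu(\rho(z^2A)_m)_m,\qquad \ell_s=\nu z^2(\rho\ell_m)_m,\\
b_s=F-zp_m+z^{-1}(\nu\rho z^4\re A_m)_m,\\
F=(1+\ell)^2z^{-3}-z=\pm2\im B+(\im B)^2/z,\\
\big(\tfrac12|B|^2+e\big)_s+\big(zpb-\nu\rho z^4\re(\bar AA_m)\big)_m+\nu\rho z^4|A_m|^2=0 .
\end{gathered}
\end{equation}
\end{lemma}

The lens energy is $|t-\zeta|^2/(\tau^2\bar my)$ times the relative energy with respect to $r/(t-\zeta)$. Lemma \ref{relen} also holds in lens variables, with the Coriolis term included in $f$.

We use the weak entropies of Lions-Perthame-Tadmor \cite{LPT}. Let $\varkappa=\sqrt{8e}$ and $M=|b|+\varkappa$. Let $\langle\cdot\rangle$ denote the average against $\frac2\pi\sqrt{1-\lambda^2}\,d\lambda$ on $[-1,1]$.

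\begin{lemma}\cite{LPT}
For $\psi\in C^{1,1}(\mathbb R)$, the functions
\[
\eta=\langle\psi(b+\varkappa\lambda)\rangle,\qquad q=\tfrac12\rho\varkappa\langle\lambda\psi(b+\varkappa\lambda)\rangle
\]
satisfy $q_b=-\eta_v$ and $q_v=p'(v)\eta_b$. Moreover, $q/p$ is the average of $\psi'(b+\varkappa\lambda)$ with weight proportional to $(1-\lambda^2)^{3/2}$. For $\psi(\xi)=\xi^2/2$ one has $\eta=b^2/2+e$ and $q=pb$.
\end{lemma}

The last lemma is the parabolic local maximum estimate, after rescaling time.

\begin{lemma}\cite[Ch.~III]{LSU}\label{moser}
Let $w_t=D((kw_m)_m+k_1w_m)+Vw+G$ on a rectangle with sides at most $1$. Assume $D>0$, $c\le k\le C$, $|k_1|\le C$ and $\int\|V\|_\infty dt\le1$. At distance $\iota$ from the lateral sides,
\[
|w|\lesssim\iota^{-C}\Big(\|w_{\rm initial}\|_\infty+\sup_t\|w\|_2+\min(1,D^{-1})\sup_t\|G\|_2\Big).
\]
\end{lemma}

\section{The Initial Datum and the Viscous Stage}

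\subsection{Construction of the datum}

The rings are indexed by $n\ge n_0$. We use non-increasing sequences $\beta_n,\sigma_n\to0$, which decrease by at most a factor $2$ at each step and satisfy $\sigma_n\le\sigma_*(\beta_n)$. The small number $\beta_{n_0}$ and the function $\sigma_*$ are fixed in Section \ref{odd}, independently of $n_0$ and of the rate of decay.

At level $n$, the letter $K$ denotes any quantity bounded by a function of $\beta_n$ and $\sigma_n$. Only finitely many such functions occur. We take $n_0$ so large, and the decay so slow, that always
\[
K\le\log\log n .
\]
We also arrange that both sequences are constant on $[N_k/2,2N_k]$, for large integers $N_k$ with $N_{k+1}>4N_k$. With $t_{n_0-1}=1$ and $\beta_{n_0-1}=\beta_{n_0}$, put
\[
t_{n+1}=\beta_nt_n,\qquad y_n=2^{n_0-n},\qquad \theta_n=e^{-n^{2/3}},\qquad w_n=e^{-n^{3/4}},
\]
\[
m_n=(y_nw_nt_n)^2\times
\begin{cases}\beta_n^{-3/2}&\text{if $n=N_k$ with $k$ odd},\\1&\text{otherwise}.\end{cases}
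\]
The ratio $q_n=m_{n+1}/m_n$ is comparable to $\beta_n^2$, with two exceptions. If $N=N_k$ with $k$ odd, then $q_{N-1}\approx\beta_N^{1/2}$ and $q_N\approx\beta_N^{7/2}$.

To parameters $\zeta_n\in\mathbb C$ we associate
\[
\tau_n=|\im\zeta_n|,\qquad R_n(t)=\sqrt{y_n}\,|t-\zeta_n|,\qquad U_n=\frac r{t-\zeta_n}.
\]
\emph{Gap $n$} lies between rings $n+1$ and $n$. One has
\begin{equation}\label{gap}
\begin{gathered}
R_n^2-R_{n+1}^2=y_{n+1}\big((t-\hat t_n)^2+\Gamma_n\big),\\
\hat t_n=\re(2\zeta_n-\zeta_{n+1}),\qquad
\Gamma_n=2\tau_n^2-\tau_{n+1}^2-2\big(\re(\zeta_n-\zeta_{n+1})\big)^2 .
\end{gathered}
\end{equation}
The initial parameters are defined by
\[
|t-\zeta_n^0|^2=\sum_{j\ge n}2^{n-j-1}\big((t-t_j)^2+\sigma_j^2t_j^2\big),\qquad(-1)^n\im\zeta_n^0>0 .
\]
They give $\hat t_n=t_n$ and $\Gamma_n=\sigma_n^2t_n^2$, and
\begin{equation}\label{zeta0}
\zeta_n^0=\tfrac12t_n\big(1+(-1)^ni+O(\beta_n)\big).
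\end{equation}

Ring $n$ has mass $m_n$ and initially occupies $|r/R_n(-1)-1|\le w_n$. On it, $\sqrt{\rho_0}$ is a multiple of a smooth cutoff that equals $1$ for $|r/R_n(-1)-1|\le(1-\theta_n)w_n$. We take $\bu_0=-x/(1+\zeta(r))$, cut off near $\partial\Omega$. Here $\zeta(r)=\zeta_n^0$ near ring $n$, and $\zeta$ is interpolated smoothly between the rings.

Near ring $n$, both $\sqrt{\rho_0}$ and $\zeta$ are $O(t_n)$, and each derivative costs $O(2^n)$. Since $\beta_n\to0$, $t_n$ decays faster than every exponential. Hence $\sqrt{\rho_0},\bu_0\in C_c^\infty(\Omega)$.

\medskip
Now fix a large $k$ and write
\[
N=N_k,\qquad \ep=\ep_k=\beta_N^{3/2}m_N,\qquad \nu_n=\ep/m_n,\qquad \varpi=t_N^{1/10},\qquad N'=N+\lceil N^{0.7}\rceil .
\]
A dimensionless quantity is \emph{negligible}, written $\negl$, if it is $O(t_N^c)$. For $n\le2N$, the factors $2^n$, $1/\theta_n$ and $1/w_n$ are $t_N^{-o(1)}$. They therefore do not affect negligibility.

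Let $j_*$ be the largest index with $\nu_{j_*}\le\varpi$. Since $m_n=t_n^2\,t_N^{o(1)}$, we have $j_*>N/2$ and $t_{j_*}\le\varpi^9$.

\subsection{The effect of viscosity on the trajectories}

For $j_*<n\le N'$, solve
\begin{equation}\label{lattice}
\zeta_n'=2\nu_n\big(2(\zeta_{n-1}-\zeta_n)+\zeta_{n+1}-\zeta_n\big),\qquad\zeta_n(-1)=\zeta_n^0,
\end{equation}
with $\zeta_{j_*}(t)=\zeta_{j_*}^0$ and $\zeta_{N'+1}(t)=\zeta_{N'}(t)$. From now on, $\zeta_n$ without an argument means $\zeta_n(-\varpi)$ for $n>j_*$ and $\zeta_n^0$ for $n\le j_*$. The quantities $R_n,U_n,\hat t_n,\Gamma_n$ refer to these values.

\begin{lemma}\label{lat}
Let $\beta=\beta_N$. Then $|\zeta_n-\zeta_n^0|\lesssim\beta^{1/2}t_n$ for $n\le N$, and $|\zeta_n-\zeta_N|\lesssim\beta^{1/2}t_N$ for $N<n\le N'$. For $n<N$,
\begin{equation}\label{clear}
\sigma_n^2t_n^2\le\Gamma_n\le(\sigma_n^2+C\nu_{n+1})t_n^2,
\end{equation}
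with one exception: if $k$ is odd, then $-C\beta\le\Gamma_{N-1}/t_{N-1}^2\le-c\beta$.
\end{lemma}

\begin{proof}
For $j_*<n\le N$ we have $\nu_nt_{n-1}\lesssim\beta^{1/2}t_n$. A continuity argument for these $n$, and the maximum principle for $n>N$, give $|\zeta_n(t)|\le t_{\min(n,N)}$ and
\begin{equation}\label{shift}
\zeta_n(t)-\zeta_n^0=4\nu_n(1+t)\big(\zeta_{n-1}^0+O(\beta^{1/2}t_{n-1})\big),\qquad j_*<n\le N .
\end{equation}
For $n\ge N$, the function
\[
C\beta^{1/2}t_N+Ct_N(1-2^{N-n})e^{-\nu_{N+1}(1+t)}
\]
is a supersolution for $|\zeta_n(t)-\zeta_N^0|$, because $\nu_{n+1}\ge2\nu_n$. Since $\nu_{N+1}\gtrsim\beta^{-1/2}$, the first assertions follow.

Insert \eqref{zeta0} and \eqref{shift} in \eqref{gap}. The change of $\zeta_{n+1}$ increases $\Gamma_n$ by an amount comparable to $\nu_{n+1}t_n^2$. Since the swirls alternate, the change of $\zeta_n$ increases $\re\zeta_n$ and decreases $\tau_n$. For $n>j_*$ it therefore decreases $\Gamma_n$ by an amount comparable to $\nu_nt_n^2/\beta$. The ratio of the decrease to the increase is comparable to $q_n/\beta$. This is $O(\beta)$ except in the exceptional case. There it is comparable to $\beta^{-1/2}$, and $\nu_{N-1}\approx\beta^2$.
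\end{proof}

\subsection{The solution up to time $-\varpi$}

The \emph{lens variables of ring $n$} are those with $(\zeta,y,\bar m)=(\zeta_n,y_n,m_n)$. The labels of the ring are normalized to $[0,1]$, and $w_n^2\lesssim\kappa\le Kw_n^2$. For $n\le N$ define
\[
E_n(t)=\sup_{t'\le t}\int_0^1\big(\tfrac12|B|^2+e\big)dm+\int^{s(t)}\!\!\int_0^1\nu\rho z^4|A_m|^2dm\,ds .
\]
Time is counted from $-1$ if $n\le j_*+1$, and from $-\varpi$ otherwise. Put $\Theta=(\log v)_m$. We call ring $n$ \emph{prepared} at a given time if, on the labels $[2\theta_n,1-2\theta_n]$,
\begin{equation}\label{prep}
\sup\big(|B|+|z-1|+\sqrt e\big)+\|\nu\Theta\|_2\le\theta_n^{10}.
\end{equation}
The rings $n\le j_*+1$ are prepared at $t=-1$, where $\Theta=0$ on these labels.

\begin{lemma}\label{early}
Suppose $E_{j_*}(t')\le\theta_{j_*}$ for some $t'\le-\varpi$. Then $E_{j_*+1}(t')\le\theta_{j_*}^{100}$. If $t'=-\varpi$, the following also hold at that time.
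\begin{enumerate}
\item The rings $j_*<n\le N$ are prepared and have lens energy at most $\theta_n^{100}$.
\item On ring $n$, $j_*<n\le N'$, one has $r/R_n=1+O(w_n)$.
\item The relative energies of the rings $n\ge N$ with respect to $U_{\min(n,N')}$ sum to at most $\theta_N^{100}$, in the lens units of ring $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use physical variables, with $y=r^2/t^2$, $\alpha=t^2a-t$ and $\mathsf F=y^2\alpha_y$. Then
\begin{equation}\label{alpha}
y_t=\frac{2y\re\alpha}{t^2},\qquad \alpha_t=-\frac{\alpha^2}{t^2}-t^2p_m+\frac{2\ep}y\mathsf F_m .
\end{equation}
The field $r/(t-\zeta)$ corresponds to $\alpha=\zeta+O(|\zeta|^2/|t|)$. Put $\tilde\alpha=\alpha-\zeta_{\min(n,N')}(t)$ on ring $n$. We assume, as a bootstrap hypothesis, that $y=y_n(1+O(w_n))$ on the rings $j_*\le n\le N'$.

\underline{Step 1}: energy. Let $H_n=\int(\frac12y|\tilde\alpha|^2+t^2e)dm$ and $D_n=2\ep\int y^2|\alpha_y|^2dy$, both over ring $n$. From \eqref{alpha},
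\[
H_n'+D_n=2\ep\re\big[\mathsf F\,\overline{\tilde\alpha}\big]_{\rm inner\ edge}^{\rm outer\ edge}
-\re\Big(\zeta_n'\int y\,\overline{\tilde\alpha}\,dm\Big)
+O\Big(\frac{|\zeta_n|}{t^2}\big(H_n+|\zeta_n|\sqrt{m_ny_nH_n}\big)\Big).
\]
The terms cubic in $\tilde\alpha$ have cancelled. The last term is negligible because $t_n\le\varpi^9$.

In the vacuum gap $n$, $\mathsf F$ is constant. It equals $y_n(1+O(w_n))$ times the difference of the edge values of $\alpha$. Put $\mathsf F_n^0=y_n(\zeta_n(t)-\zeta_{n+1}(t))$. Then \eqref{lattice} reads $m_ny_n\zeta_n'=2\ep(\mathsf F^0_{n-1}-\mathsf F^0_n)$. Hence the first two terms on the right equal
\[
2\ep\re\big[(\mathsf F-\mathsf F^0)\overline{\tilde\alpha}\big]
+O\Big(\ep\big(|\mathsf F_{n-1}^0|+|\mathsf F_n^0|\big)\big(\osc\tilde\alpha+w_n\sup|\tilde\alpha|\big)\Big).
\]
On ring $n$,
\[
\ep y_n(\osc\tilde\alpha)^2\lesssim w_nD_n,\qquad \sup|\tilde\alpha|^2\lesssim(\osc\tilde\alpha)^2+H_n/(m_ny_n).
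\]
So for $j_*+1<n<N$, where $\nu_n\le1$, the quantities $\mathsf H_n=(\sup H_n+\int D_n)/(m_ny_nt_n^2)$ satisfy
\begin{equation}\label{Hn}
\mathsf H_n(t)\le Kw_n+K\sum_{|j-n|\le1}\Big(w_n\mathsf H_j(t)+\int_{-1}^t\mathsf H_j\Big).
\end{equation}
On ring $j_*$, the hypothesis bounds the inner edge value of $\tilde\alpha/t_{j_*}$ in $L^2_t$ by $C(\theta_{j_*}/\nu_{j_*})^{1/2}$. Its work on ring $n=j_*+1$ is thus at most $K((\nu_n+w_n)\mathsf H_n)^{1/2}$. So \eqref{Hn} holds for this $n$ without the term $j=j_*$.

For $n=N$, let $\mathsf H_N$ include all rings $n\ge N$, and add their identities. Each gap $N\le n<N'$ contributes a dissipation $c\ep y_n|\tilde\alpha^+-\tilde\alpha^-|^2$, where $\tilde\alpha^\pm$ are the edge values. Let $D$ be the total dissipation, including these terms and the region inside ring $N'$. Summing differences from ring $N$ inward gives
\[
|\tilde\alpha|\lesssim\sup_{\text{ring }N}|\tilde\alpha|+(D/\ep y)^{1/2}.
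\]
The labels inside ring $N'$ contribute the forcing $|\zeta'_{N'}|\int y|\tilde\alpha|\,dm\lesssim\ep t_N\sup y|\tilde\alpha|$. This is at most
\[
\tfrac14D+C\ep y_{N'}\Big(t_N^2+\sup_{\text{ring }N}|\tilde\alpha|^2\Big).
\]
Hence \eqref{Hn} holds for $n=N$, with $j\le N$ and an additional term $K2^{N-N'}$.

Gronwall's inequality for $\max_n2^{n^{0.7}}\mathsf H_n$ now gives $\mathsf H_n\le e^{-n^{0.69}}$. This is smaller than any fixed power of $\theta_n$. It follows that $\int\sup|\alpha|\,t^{-2}dt$ is negligible on each ring $j_*\le n\le N'$. This closes the bootstrap and proves everything except preparedness.

\underline{Step 2}: preparedness. On the normalized labels $[\theta_n,1-\theta_n]$, $\Theta$ vanishes initially, and
\[
\ep\Theta_t=\re(\alpha_t/t^2+\alpha^2/t^4)-2p\Theta .
\]
While $t^2\rho$ stays within a factor $2$ of $\rho_0$, the integral $\int p\,dt/\ep$ is negligible. Integrate by parts in time and use $|\zeta_n'|\le K\nu_nt_n$. With norms in the normalized label,
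\[
\|\ep\Theta\|_2\lesssim\varpi^{-2}\big(\sup_t\|\tilde\alpha\|_2+K\varpi t_n\big).
\]
The oscillation of $\log v$ is therefore $O(t_n/(\nu_n\varpi^2))$, which is negligible. Since $y$ is constant in time up to a negligible error, the assumption on $t^2\rho$ persists. At $t=-\varpi$, the displayed bound gives the bound on $\nu\Theta$ in \eqref{prep}.

Finally, apply Lemma \ref{moser} to $\tilde\alpha$, with $D=\nu_n/w_n$, $V=-\alpha/t^2$ and $G=-\zeta_n'-\alpha\zeta_n/t^2+2t^2p\Theta$. On $[2\theta_n,1-2\theta_n]$ it gives
\[
|\tilde\alpha|/t_n\lesssim\theta_n^{-C}\big(\mathsf H_n^{1/2}+Kw_n\big).
\]
There also $|z-1|+e\le Kw_n$ in lens variables. This proves \eqref{prep}.
\end{proof}

\section{Estimates Independent of the Viscosity}

\subsection{Emission of energy from a ring}

The \emph{outer cut of depth $\mu$} of a ring is the weight $\chi_\mu$ that equals $1$ below the normalized label $1-2\mu$, equals $0$ above $1-\mu$, and is affine in between. The energy emitted through it is
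\[
\Phi(t)=\int^{s(t)}\!\!\int|\chi_\mu'|\big(zpb-\nu\rho z^4\re(\bar AA_m)\big)dm\,ds .
\]
Inner cuts are defined symmetrically, with $\Phi$ counted positive inward.

The proof of the next lemma uses the density derivative estimate of Kanel' and Bresch-Desjardins \cite{Kanel,BD} to control entropy production, as in \cite{CP}. It also uses an interaction functional of the Varadhan type, as in \cite{GP}.

\begin{lemma}\label{emit}
Let $n\le N$. Start from $t=-1$ if $n\le j_*+1$, or from $t=-\varpi$ if $n>j_*$, and suppose that ring $n$ is prepared then. Let $2\le\varrho\le4/\beta_n$, $t'\le\varrho t_n$, $\theta_n\le E\le c$ and $\mu=\sqrt E$. Suppose that up to time $t'$,
\[
E_n\le E,\qquad E_n(t)\le\theta_n\ \text{ for }t\le0,\qquad \iint|\chi_\mu'|\,p\,dm\,ds\le E^{0.7}.
\]
Then, for either cut of depth $\mu$ and all $t\le t'$,
\[
\Phi(t)\le C(\varrho)\frac{\sqrt{E\tilde E}}{\log(1/E)},\qquad \tilde E=E+\theta_n\log(1/t_n).
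\]
\end{lemma}

\begin{proof}
We treat the outer cut; the inner one is the same. Write $\theta=\theta_n$ and $\cL=\log(1/t_N)$. We have $\int\nu\,ds\le K\varpi$ and $t_N^C\le\nu\le t_N^{-C}$.

Since $z_s=b$, we have $\|z-1\|_2\lesssim\sqrt E$. By monotonicity, $|z-1|\lesssim E^{1/4}$ on $[\frac18,1-\frac\mu2]$. All intervals $I$ below lie between $[\frac14,1-\mu]$ and this interval. When we pass to a smaller interval, we use a cutoff $\chi$ with $|\chi'|\lesssim\cL/\mu$. Put
\[
\cB(I)=\sup_s\int_I\nu^2\Theta^2+\iint_I\nu p\,\Theta^2 .
\]

\underline{Step 1}: a rough bound for $\cB$. Let $A_r=\re A$ and $W=\frac12\nu^2\Theta^2-\nu\Theta A_r$. The viscous term in the equation for $A_r$ is $\nu\Theta_s$, and $p_m=-2p\Theta$. So
\begin{equation}\label{BD}
W_s+2\nu p\Theta^2=\frac{\nu_s}\nu\,\nu\Theta(\nu\Theta-A_r)-\nu A_r(\rho(z^2A_r)_m)_m-\nu\Theta\big(\pm2\im A-\re A^2\big).
\end{equation}
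Multiply by $\chi^2$ and integrate.

Where $\nu_s\le0$, the first term on the right is at most $|\nu_s/\nu||A|^2/4$, and this integrates to $O(\tilde E)$. Where $\nu_s>0$, Gronwall's inequality gives a factor $C(\varrho)$.

For the second term, integrate by parts. Since $\int v\,dm\lesssim1$,
\begin{equation}\label{sob}
\int_S|A_m|\lesssim\Big(\int_S\rho|A_m|^2\Big)^{1/2}\quad\text{for every }S\subset I .
\end{equation}
So this term gives $O(E)$, together with the cutoff term $\iint\chi|\chi'|(\nu\rho|A||A_m|+\nu|A|^2)$. Now $p\Theta^2=\kappa\rho_m^2$ and $\int\rho\,dm\le E/\kappa$. Therefore
\begin{equation}\label{rho}
\int\nu\|\chi^2\rho\|_\infty\,ds\le\negl\cdot\Big(1+\iint\chi^2\nu p\Theta^2\Big)^{1/2},
\end{equation}
and the cutoff term is absorbed. On the set $I$ where $\chi=1$, we obtain
\begin{equation}\label{BT}
\cB(I)\le C(\varrho)(\tilde E+\mathcal T),\qquad \mathcal T=\int\Big|\int\chi^2\nu\Theta\re A^2\,dm\Big|ds .
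\end{equation}
The same bound holds for the $\chi^2$-weighted version of $\cB$.

While $\|\chi\nu\Theta\|_2\le1/t_N$, the bounds on $\int v$ and $\int\rho$ give $|\log v|\lesssim\cL+|\log\chi|$. Integrating by parts in $\mathcal T$ and using \eqref{sob}, we get $\mathcal T\lesssim\cL E$. By continuity, $\cB\le\cL^2$. By \eqref{rho}, $\int\nu\|\rho\|_\infty ds$ is now negligible. So is the viscous flux $\iint\nu\rho(M+|B|)|A_m|$.

\underline{Step 2}: angular momentum. The maximum principle for $L$ gives $|\ell|\le t_N^{-2}$. For $j\ge2$, \eqref{lens} gives
\[
\frac d{ds}\int\chi^j\ell^8\lesssim j^2\|\chi'\|_\infty^2\,\nu(1+\|\rho\|_\infty)\int_{\{\chi>0\}}(\chi^j+2^{-j})\ell^8 .
\]
Take $j=C\cL$. By \eqref{prep}, $\|\ell\|_8\lesssim\theta^{10}$ on a smaller interval.

Since $|\im A|\lesssim|\ell|+|z-1|$, we have $\|\im A\|_4^2\lesssim\sqrt E$. Hence $\re A^2$ may be replaced by $A_r^2$ in \eqref{BT}. For $V\ge1$, \eqref{sob} gives $\|A_r\|_\infty\lesssim V+\int_{|b|\ge V}|\partial_mA_r|$. Splitting the integral at $|b|=V$, we find
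\begin{equation}\label{Tbig}
\mathcal T\lesssim\cL D_V+\negl,\qquad D_V=\iint_{\{\chi>0,\,|b|\ge V\}}\nu\rho|\partial_mA_r|^2,\qquad V=\varpi^{-1/10}.
\end{equation}

\underline{Step 3}: entropy balances. Let $\psi(0)=\psi'(0)=0$ and $|\psi''|\lesssim1$. Put $S=\nu\rho z^4\partial_mA_r$. From \eqref{lens},
\begin{equation}\label{ent}
\begin{split}
\eta_s+\Big(zq-\frac{\eta_bS}z\Big)_m+\nu\rho z^4\eta_{bb}|\partial_mA_r|^2
={}&\eta_bF+\frac vz(q-bq_b)-\frac{Sv}{z^3}(b\eta_{bb}-\eta_b)\\
&+\frac{S\varkappa\Theta}{2z}\langle\lambda\psi''\rangle .
\end{split}
\end{equation}
We have $|\eta|\lesssim M^2$, $|q|\lesssim pM$ and $v|q-bq_b|\lesssim eM$.

Test the equation for $b$ with a weight whose derivative is $\one_I-|I||\chi_\mu'|$. The hypothesis on the cut then gives $\iint_Ip\lesssim\sqrt E$. Since $e^2=\kappa p$ and $\rho\varkappa^2=8p$, all terms of \eqref{ent} outside the derivatives have $L^1$ norm $O(E+\cB)$.

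For $\psi(\xi)=\xi|\xi|$ we have $q\approx pM$. By \eqref{ent}, the averages of $\int zq\,ds$ over any two cutoff layers differ by $O(E+\cB)$. Hence each of them is $O(Q+E+\cB)$, where $Q=\iint_{[1/3,2/3]}pM$.

\underline{Step 4}: interaction. For $V>0$, take
\[
\psi_1(\xi)=\frac{V^2\xi_+^2}{V^2+\xi_+^2},\qquad\psi_2(\xi)=\xi_+^2 .
\]
The ratio $\psi_2/\psi_1=1+\xi^2/V^2$ increases on $\xi>0$. With $\xi=b+\varkappa\lambda$ and $\xi'=b+\varkappa\lambda'$,
\[
\eta_1q_2-\eta_2q_1=\frac{\rho\varkappa}{4V^2}\big\langle\!\big\langle(\lambda'-\lambda)(\xi'^2-\xi^2)\psi_1(\xi)\psi_1(\xi')\big\rangle\!\big\rangle
\ge cV^2pM\,\one_{\{b\ge0,\,M\ge V\}} .
\]
The integrand is nonnegative, and the lower bound comes from $\lambda,\lambda'\in[\frac12,1]$. Also
\[
|\eta_1\partial_b\eta_2|+|\eta_2\partial_b\eta_1|\lesssim V^2M,
\]
as one checks separately for $\varkappa\ge|b|/2$ and $\varkappa<|b|/2$.

Differentiate the functional $\iint_{m<m'}(\chi\eta_1)(m)(\chi\eta_2)(m')$, which is $O(E^2)$. The fluxes give $\int\chi^2z(\eta_1q_2-\eta_2q_1)$, up to a viscous term whose time integral is $V^2\negl$. Each source or cutoff term is multiplied by an integral of size $O(E)$. Adding the same estimate with $\xi$ replaced by $-\xi$, we obtain
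\[
\iint\chi^2pM\one_{\{M\ge V\}}\lesssim V^{-2}E(Q+E+\cB)+\negl .
\]
The states with $M<V$ contribute $O(V\sqrt E)$ to $Q$. Taking $V^2$ to be a large multiple of $E$ gives $Q\lesssim E+\cB$. Thus, on a smaller interval and for every $V$,
\begin{equation}\label{inter}
\iint pM\lesssim E+\cB,\qquad\iint pM\one_{\{M\ge V\}}\lesssim V^{-2}E(E+\cB)+\negl .
\end{equation}

\underline{Step 5}: slow energy does not become fast. Let $\theta\le V_0<V_1\le\varpi^{-1/10}$ and $J=\log(V_1/V_0)$. Choose $\psi$ even, with $\psi=0$ on $[0,V_0]$, $\psi''(\xi)=J^{-1}\log(\xi/V_0)$ on $[V_0,V_1]$, and $\psi''=1$ beyond.

Both $\psi''(\xi)$ and $\omega(\xi)=\psi'(\xi)/\xi$ are $J^{-1}$-Lipschitz functions of $\log|\xi|$. Hence
\[
|\langle\lambda\psi''\rangle|\le J^{-1}\Big\langle\log\frac M{|b+\varkappa\lambda|}\Big\rangle\lesssim J^{-1}.
\]
Moreover $|b\eta_{bb}-\eta_b|\lesssim V_1$, so the corresponding term of \eqref{ent} is negligible.

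Next, $F=-4(z-1)+O((z-1)^2+|\ell|+\ell^2)$. Add $\psi(2z-2)$ to $\eta$. The linear part of $F$ then contributes
\[
\big\langle4(z-1)\,\xi\,\big(\omega(2z-2)-\omega(\xi)\big)\big\rangle\lesssim J^{-1}\big(M^2+(z-1)^2\big),
\]
because $|\xi\xi'|\,\big|\log|\xi/\xi'|\big|\lesssim\xi^2+\xi'^2$.

The remaining sources are supported where $M\ge V_0$, a set of mass $O(E/V_0^2)$. We bound the terms with $\ell$ by Step 2. We bound the term $eM$ by $e^2=\kappa p$ and \eqref{inter}. The modified entropy is nonnegative, and it vanishes initially by \eqref{prep}. Finally, $\eta_{bb}\ge\frac12$ where $|b|\ge V_1$. Therefore
\begin{equation}\label{fast}
\begin{split}
c\iint_{|b|\ge V_1}\chi\nu\rho|\partial_mA_r|^2-\iint\chi'zq
\lesssim{}&\frac{\sqrt{E(E+\cB)}}J+\min\Big(E^{5/4},\frac E{V_0}\Big)\\
&+\frac{\theta^{10}+\sqrt{\kappa(E+\cB)}}{\sqrt{V_0}}+\negl .
\end{split}
\end{equation}

\underline{Step 6}: conclusion. First take $V_0=\varpi^{-1/20}$ and $V_1=\varpi^{-1/10}$, so that $J\approx\cL$. By \eqref{inter} and $\cB\le\cL^2$, the flux term in \eqref{fast} is negligible. So are all terms on the right except the first. Together with \eqref{BT} and \eqref{Tbig}, this gives, for nested intervals $I'\subset I$,
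\[
\cB(I')\le C(\varrho)\big(\tilde E+\sqrt{E\,\cB(I)}\big).
\]
Iterate $O(\log\cL)$ times, starting from $\cB\le\cL^2$. This yields $\cB\le C(\varrho)\tilde E$.

Now take $V_0=E^{2/5}$ and $V_1=E^{1/3}$. Let $\chi$ increase from $0$ to $1$ on $[\frac14,\frac12]$ and equal $\chi_\mu$ afterwards. By \eqref{inter}, the flux through $[\frac14,\frac12]$ is at most $C(\varrho)E^{1/5}\tilde E$. Hence \eqref{fast} gives
\[
\iint|\chi_\mu'|zq\le C(\varrho)\frac{\sqrt{E\tilde E}}{\log(1/E)} .
\]
Here we used $E^{1/5}(\tilde E/E)^{1/2}\lesssim1/\log(1/E)$, which follows from $E\ge\theta_n$ and $\log(1/t_n)\le Kn$.

Finally, $|pb-q|\lesssim V_1p$. So replacing $q$ by $pb$ costs $O(E^{1/3+0.7})$. The viscous part of $\Phi$ is negligible.
\end{proof}

\subsection{Comparison fields}

In gap $j$, put $r_-=(1+\varsigma)R_{j+1}$ and $r_+=(1-\varsigma)R_j$. The margin $\varsigma$ is $1/100$ unless stated otherwise. The intervals complementary to the $(r_-,r_+)$ are the \emph{zones} of the rings. The zone of ring $N'$ extends to the origin. The wall counts as ring $n_0-1$, with $R=4$, $U=0$ and no margin.

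Let $U=U_j$ on zone $j$, and let $U$ be affine in $r$ on each $[r_-,r_+]$. Let $d$ be the distance to the union of the zones. On $[r_-,r_+]$, the force $f$ is $i$ times the difference between $U\im U/r$ and its affine interpolant. In particular it vanishes at $r_\pm$. Differentiating in $r$ and using \eqref{gap} and Lemma \ref{lat}, we obtain the following bounds.

\begin{itemize}
\item[(U1)] Let $j<N$ and $t\le2t_{j+1}$. In gap $j$ and its two zones, $|\nabla U|\le K$ and $|f|\le Kd$, in the lens variables of an adjacent ring. The same holds in all gaps $j\ge N$ together, in the lens variables of ring $N$. In this case put $g=1$.

\item[(U2)] Let $j<N$ and $0\le t\le2t_j$. Suppose $R_j-R_{j+1}\ge h\sqrt{y_{j+1}}\,t_j$, and take $\varsigma\le h/100$. In physical variables, put $\tilde t=t+t_{j+1}$ and
\[
g^2=\frac{t_{j+1}}{\tilde t^{\,3}}+\frac1{\tilde t\,t_j}.
\]
Then $\nabla^{\rm sym}U\ge-C(h)g$ in gap $j$ and its two zones. In the gap, $|U_r|\le C(h)/t_j$ and $|f|\le C(h)g^2d$. Moreover $\int_0^{2t_j}g\,dt\lesssim1$. For $t\le2t_{j+1}$ we may take $\varsigma=1/100$, with absolute constants.

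\item[(U3)] Let $\bar t=t_{\min(j,N)}$ and $t\ge2\bar t$. Put $g^2=\bar t/t^3$. Then $\nabla U=\mathbb I_2/t+O(\bar t/t^2)$ and $|f|\lesssim g^2d$ in gap $j$ and its two zones.
\end{itemize}

A \emph{region} is a weight $\chi$ bounded by cuts, by the centre or by the wall. Its \emph{functional} is
\[
Y=\int\chi\big(\tfrac12|u-U|^2+e+g^2d^2\big)dm .
\]
Along a particle in a gap, $d_t\le|u-U|+(\re U_r)d$.

Suppose that the labels of each cut lie in the zone of their ring. Then Lemma \ref{relen} gives
\[
Y'+\text{dissipation}\le\gamma Y+\sum_i\omega_i\Phi_i' .
\]
Here $\gamma$ is integrable by (U1)--(U3). The $\Phi_i$ are the energies emitted into the region. The factors $\omega_i>0$ convert units, and $\omega_i'\le\gamma\omega_i$. We have dropped the viscous source in \eqref{rel}, whose time integral is negligible. In case (U1) this is because $\int\nu\,ds\le K\varpi$. In physical variables at level $n$, it is because $\nu_nt_{n-1}\le t_N^{1-o(1)}$.

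If $\Phi_i\le\Phi_i^*$ for constants $\Phi_i^*$, then
\begin{equation}\label{gron}
\tilde Y=Y+\sum_i\omega_i(\Phi_i^*-\Phi_i)\quad\text{satisfies}\quad\tilde Y'+\text{dissipation}\le\gamma\tilde Y .
\end{equation}
Thus upper bounds on the $\Phi_i$ control $Y$, the dissipation and $|\Phi_i|$.

We shall use three further facts. In them, $\Lambda$ depends on the constants in (U1)--(U3) and on the margins.

\begin{itemize}
\item[(F1)] In the lens variables of ring $j$, $|B|\le|u-U|+\Lambda|z-1|$ and $z_s=b$. By Gronwall's inequality, the functionals that contain the labels of ring $j$ control $E_j$ and $\|\sup_s|z-1|\|_2^2$, given their initial values. If $E_j\le E$, ordering shows that the labels at depth at least $\sqrt E/2$ satisfy $|z-1|\lesssim E^{1/4}$. For small $E$, they therefore lie in the zone.

\item[(F2)] Integrate the inequality for $d_t$ and apply Chebyshev's inequality. The labels of a region that have ever reached the middle third of a given gap have mass at most $\Lambda\sup Y$, in the corresponding units.

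\item[(F3)] Suppose $E_j\le E$. Let $\chi$ be the region beyond a cut of depth $\sqrt E$, with functional at most $\Lambda E$ in lens units. Let $\phi(z)$ be a cutoff supported in the zone and equal to $1$ near $z=1$. Then, up to a negligible viscous term,
\[
\frac d{ds}\int\chi\phi\,b=\int\chi'\phi zp+\int\chi\Big(\phi'b^2+\phi F+\frac{(z\phi)'}ze\Big).
\]
By (F2), the labels with $\chi\phi\ne0$ have mass at most $\Lambda\sqrt E$. Also $|F|\lesssim|B|+|B|^2$. Hence the impulse through the cut is at most $\Lambda E^{3/4}$. For small $E$ this is the last hypothesis of Lemma \ref{emit}.
\end{itemize}

\subsection{The flow before the encounters}

A cut of depth $\sqrt{\theta_j}$ in ring $j$ is called \emph{standard}. The region of gap $j$ lies between the standard outer cut of ring $j+1$ and the standard inner cut of ring $j$. We follow it from $t=-1$ if $j\le j_*$, and from $t=-\varpi$ otherwise. The \emph{central region} lies inside the standard inner cut of ring $N$.

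\begin{lemma}\label{quiet}
\emph{(a)} Let $j_0\le N$ and $t'\le2t_{j_0}$, and suppose $E_{j_0}(t')\le\theta_{j_0}$. For $j<j_0$, the following are at most $j^{-1/7}\theta_j$ up to time $t'$, in lens units: $E_j$, the functional of gap $j$, and $|\Phi|$ at the cuts of that region.

\emph{(b)} These bounds hold with $j_0=N$ and $t'=2t_N$. Moreover, $E_N$ and the functional of the central region are at most $N^{-1/7}\theta_N$.
\end{lemma}

\begin{proof}
Suppose first that the rings involved are prepared at their starting times, with initial energies at most $\theta_j^{10}$. Assume, as a bootstrap hypothesis, that $E_j$ and the gap functionals are at most $\theta_j$. By (F1), (F3) and Lemma \ref{emit}, each cut of these regions satisfies
\[
\Phi\le C\frac{\theta_j\sqrt{\log(1/t_j)}}{\log(1/\theta_j)}\le Kj^{-1/6}\theta_j .
\]
By (U1) and \eqref{gron}, the gap functionals and $|\Phi|$ are at most $Kj^{-1/6}\theta_j$. Here we used $\theta_{j+1}\approx\theta_j$. The energy identity between the two cuts of a ring, with (F1), gives the same bound for $E_j$. This improves the hypothesis.

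Apply this argument on $[-1,-\varpi]$ with $j_0=j_*+1$. Lemma \ref{early} improves the hypothesis on $E_{j_*+1}$, so we reach $t=-\varpi$. That lemma then supplies the initial conditions for all the other rings. This proves (a). For (b), include the central region in the same argument, using the second part of (U1).
\end{proof}

The outer rings carry much more internal energy than the inner ones. The next lemma shows that this energy does not reach level $n$.

\begin{lemma}\label{isol}
For $n_0\le n\le N$ there is a standard inner cut of a ring $j_0\le n-3$, or else the wall, with the following properties on $[0,2t_{n-1}]$.
\begin{enumerate}
\item Its labels stay in their zone.
\item It emits at most $n^{-1/8}m_ny_n$ inward, in physical units.
\item At $t=0$, the functional of the labels from ring $n$ up to this cut is at most $n^{-1/8}m_ny_n$, with the weights \emph{(U2)} and any margins $\varsigma\ge1/K$.
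\end{enumerate}
Inside this cut, the relative energy and the dissipation are $O(m_ny_n)$, for the field $U$ with $U_{n-1}$ extended to the origin. For $n=n_0$, extend $U_{n_0}$ instead; the bound is then $Km_ny_n$.
\end{lemma}

\begin{proof}
Let $j_0$ be the largest $j$ with $\theta_jm_jy_j\ge n^{1/100}m_ny_n$. If there is none, use the wall. Then $n-j_0=O(n^{2/3})$, and
\[
Kj_0^{-1/7}\theta_{j_0}m_{j_0}y_{j_0}\le n^{-1/8}m_ny_n .
\]
So (3) follows from Lemma \ref{quiet}(b) by summing a geometric series.

Assume, as a bootstrap hypothesis, that $E_{j_0}$ and the inner functional are at most $\theta_{j_0}$ in the units of ring $j_0$. Then (F1), (F3) and Lemma \ref{emit} give (1) and (2). At $t=0$, the rings $j\ge n$ have relative energy $O(m_ny_n)$ with respect to $U_{n-1}$. So (U2) and \eqref{gron} give the last assertion.

In the units of ring $j_0$, this bound is at most $Kn^{-1/100}\theta_{j_0}$. It controls $|\Phi|$ at the inner cut, and Lemma \ref{quiet}(a) controls the outer cut. Hence $E_{j_0}\le\theta_{j_0}/2$, and the bootstrap closes.
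\end{proof}

From now on, every region used at level $n$ ends at this cut. Its functional includes the corresponding term of \eqref{gron}.

\section{Proof of Theorem \ref{main}}

\subsection{Mean radii and impulses}

Let $\chi^j$ be the standard outer cut of ring $j$, extended by $1$ to all inner labels. Put $\chi_j=\chi^j-\chi^{j+1}$ and
\[
\tilde m_j=\int\chi_j\,dm,\qquad x_j=\frac1{\tilde m_j}\int\chi_jr\,dm-R_j,\qquad P_j=\int|(\chi^j)'|\,rp\,dm\ge0 .
\]
Thus $x_j$ is the mean displacement of ring $j$, and $P_j$ is the force that it exerts outward.

\begin{lemma}\label{mean}
There are functions $G_j\ge P_{j+1}$ such that
\begin{equation}\label{ode}
\tilde m_j\Big(x_j''+\frac{3\tau_j^2}{|t-\zeta_j|^4}x_j\Big)=G_j-P_j+\mathcal R_j .
\end{equation}
For $n\le N$ and $j\in\{n-1,n\}$ with $j\ge n_0$, the integral of $\mathcal R_j$ over any subinterval of $[0,2t_{n-1}]$ is at most $n^{-1}m_n\sqrt{y_n}$ in absolute value.
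\end{lemma}

\begin{proof}
The radial momentum equation gives
\begin{equation}\label{mom}
\int\chi_jr_{tt}=P_{j+1}-P_j+\int\chi_j\Big(\frac{L^2}{r^3}+\frac er\Big)-\ep\int\Big(\frac{\chi_j}r\Big)_m\rho r^4\re a_m .
\end{equation}
Lemma \ref{isol} bounds $\int\rho\,dm$ and the dissipation by $Km_ny_n$. By ordering, it also gives $r=t_nt_N^{o(1)}$ on the support of $\chi_j$. The lower bound here comes from the internal energy of the enclosed mass. By the Cauchy-Schwarz inequality, the time integral of the viscous term is at most $m_n\sqrt{y_n}\,(\nu_nt_n)^{1/2}t_N^{-o(1)}$. This is negligible.

Let $L_j=y_j\im\zeta_j$, so that $R_j''=L_j^2/R_j^3$. Put $\ell=L/L_j-1$. By convexity of $r^{-3}$,
\[
\frac{L^2}{r^3}-\frac{L_j^2}{R_j^3}+\frac{3L_j^2}{R_j^4}(r-R_j)\ge-C\frac{L_j^2}{R_j^3}\min(|\ell|,1).
\]
Let $G_j-P_{j+1}$ be the integral against $\chi_j$ of $e/r$ plus the positive part of the left side.

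It remains to bound $\ell$. Let $\psi(\ell)=\sqrt{1+\ell^2}-1$, and let $\chi$ be the weight between the standard cuts of ring $j$. We have $\rho r^4\im a_m=\rho r^2L_m-2L$, and $(1+|\ell|)\psi''$ is integrable. So \eqref{Lag} gives
\[
\frac d{dt}\int\chi\psi(\ell)\lesssim\ep\int|\chi'|\big(1+\rho r^4|a_m|/|L_j|\big).
\]
The time integral of the right side, divided by $m_j$, is negligible as before. By Lemma \ref{quiet}, $\int\chi\psi(\ell)\lesssim\theta_jm_j$ at $t=0$. Hence $\int\chi_j\min(|\ell|,1)\lesssim\sqrt{\theta_j}\,m_j$. Since $\int L_j^2R_j^{-3}dt\lesssim\sqrt{y_j}$, the lemma follows.
\end{proof}

The Green function of the operator in \eqref{ode} is
\[
\mathcal G_j(t,t')=\frac{|t-\zeta_j||t'-\zeta_j|}{2\tau_j}\sin2\big(s(t)-s(t')\big).
\]
By \eqref{zeta0} and Lemma \ref{lat},
\begin{equation}\label{green}
\begin{aligned}
&0\le\mathcal G_j(t,t')\le t-t'&&\text{for }0.9t_j\le t'\le t,\\
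&\mathcal G_j(t,t')\ge ct&&\text{for }0.9t_j\le t'\le2t_j,\quad t\ge t_{j-1}/2 .
\end{aligned}
\end{equation}

\subsection{Passage through one gap}

We say that $\mathrm H_n(E)$ holds if the following two conditions hold.
\begin{itemize}
\item $E_n(2t_n)\le E$.
\item At $t=2t_n$, the functional of the rings $j\ge n$ is at most $Em_ny_n$, with the weights (U3) and with $U_n$ extended outward.
\end{itemize}
Lemmas \ref{quiet} and \ref{isol}, with (F1), give
\begin{equation}\label{triv}
\mathrm H_N(N^{-1/9}),\qquad\text{and}\qquad\mathrm H_n(Cq_n)\ \text{ for }n<N .
\end{equation}

\begin{lemma}\label{step}
Let $n_0\le n\le N$, and assume $\mathrm H_n(E)$ with $n^{-1/9}\le E\le c$. Let $t^*\in[\frac12t_{n-1},2t_{n-1}]$, and suppose
\[
R_{n-1}-R_n\ge h\sqrt{y_n}\,t_{n-1}\quad\text{on }[0,t^*],\qquad1/K\le h\le1 .
\]
For suitable constants, let $\omega$ be either of
\begin{equation}\label{omega}
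\frac{C(h)}\varrho+\frac{C(h,\varrho)}{\log(1/E)}\quad\Big(2\le\varrho\le\frac1{4\beta_n}\Big),\qquad\qquad\frac{C(h,\beta_n)}{\log(1/E)} .
\end{equation}
If $\omega\le1$, then
\begin{equation}\label{noearly}
\int_0^{t^*}P_n\,dt\le\omega E\,m_n\sqrt{y_n}.
\end{equation}
If moreover $n>n_0$, then
\begin{gather}
|x_{n-1}(t^*)|/t_{n-1}+|x_{n-1}'(t^*)|\le\omega E\,q_{n-1}\sqrt{y_n},\label{target}\\
\mathrm H_{n-1}(E')\ \text{ holds with }\ E'=Cq_{n-1}\Big(E+\frac1{m_n\sqrt{y_n}}\int_{t^*}^{2t_{n-1}}P_n\,dt\Big).\label{next}
\end{gather}
\end{lemma}

\begin{proof}
Use the margin $h/100$ in gap $n-1$. Measure masses in units of $m_n$, velocities in units of $\sqrt{y_n}$, and energies in units of $m_ny_n$. Errors of size $n^{-1/8}$ are smaller than $E/\log(1/E)$, and we absorb them without comment.

\underline{Step 1}: little energy lies beyond ring $n$. Let $t'=\varrho t_n$ for the first choice of $\omega$. For the second, let $t'=t^*$ and $\varrho=4/\beta_n$. Let $E_1=C(h,\varrho)E$, and cut ring $n$ on its outer side at depth $\sqrt{E_1}$. Let $Y^+$ be the functional outside this cut, from $t=0$ on. Let $Y^-$ be the functional inside it, from $t=2t_n$ on.

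Assume, as a bootstrap hypothesis, that both functionals and their dissipations are at most $CE$. Then $\mathrm H_n(E)$ and (F1) give $E_n\le E_1$. By (F3), Lemma \ref{emit} applies. Since $\theta_n\log(1/t_n)\le E$, it gives $\Phi\le C(h,\varrho)E/\log(1/E)$. By (U2), Lemma \ref{isol} and \eqref{gron},
\begin{equation}\label{Yplus}
Y^++|\Phi|\le C(h,\varrho)\frac E{\log(1/E)}\qquad\text{on }[0,t'].
\end{equation}

Inside the cut, (U3) applies. The expansion $\mathbb I_2/t$ damps $\frac12|u-U|^2+e$ at the rate $2/t$, while $g^2d^2$ is damped at the rate $1/t$. All other coefficients are $O(t_n^{1/2}t^{-3/2})$. Gronwall's inequality for $tY^-$ gives
\[
Y^-(t)\le C\frac{t_n}tE+C(h,\varrho)\frac E{\log(1/E)} .
\]
Since $\omega\le1$, this closes the bootstrap.

For the first choice of $\omega$, remove the cut at time $t'$. Apply \eqref{gron} to the combined functional on $[t',t^*]$. By (U2) and (U3), this costs only a factor $C(h)$.

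Let $Y$ denote $Y^+$ before $t'$, and the combined functional afterwards. In both cases, $Y$ accounts for every label outside the zone of ring $n$ on its outer side. By the choice of constants in \eqref{omega},
\begin{equation}\label{Ysmall}
C(h)\sup_{[0,t^*]}Y\le\omega E
\end{equation}
for each constant $C(h)$ that occurs below.

\underline{Step 2}: proof of \eqref{noearly}. Let $\phi(t,r)$ decrease from $1$ to $0$ across the middle third of gap $n-1$, and be transported by $U$. Put $\psi=\phi-\chi^n$. Up to a negligible viscous term, as in \eqref{mom},
\[
\frac d{dt}\int\psi r_t=P_n+\int\psi\Big(\frac{L^2}{r^3}+\frac er\Big)+\int\phi_r\big(e+r_t\re(u-U)\big).
\]
A label with $\psi\ne0$ or $\phi_r\ne0$ either lies in the outer layer of ring $n$ of mass $2\sqrt{\theta_n}$, or has reached the middle third of the gap. By (F2), these labels have mass at most $C(h)\sup Y+2\sqrt{\theta_n}$.

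Where $\psi>0$, the second term on the right is nonnegative and may be dropped. Where $\psi<0$, we have $r\ge t_{n-1}/C(h)$ and $L^2/r^3\le|u|^2/r$. Also $|\phi_r|\le C(h)/t_{n-1}$. By ordering, all the labels involved satisfy $r\lesssim t_{n-1}$, and so $|U|\lesssim1$ on them. Integration and \eqref{Ysmall} give \eqref{noearly}.

\underline{Step 3}: proof of \eqref{target}. Use the lens variables of ring $n-1$. Let $\phi(z)$ be a cutoff in its zone, and put $I=\int\phi B\,dm$, the integral being over all labels. By \eqref{lens}, up to a negligible viscous term,
\[
|I_s\pm2iI|\le C(h)\int_{\phi\ne0}(|B|^2+e).
\]
Initially $|I|\lesssim\sqrt{\theta_n}$. So $|I|\le C(h)(q_{n-1}\sup Y+\sqrt{\theta_n})$.

The weights $\phi$ and $\chi_{n-1}$ differ only on the standard layers and on displaced labels. By (F1), (F2) and the Cauchy-Schwarz inequality, $\int\chi_{n-1}b\,dm$ satisfies the same bound as $I$. Since $z_s=b$, so does $\int\chi_{n-1}(z-1)\,dm$. This gives \eqref{target}.

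\underline{Step 4}: proof of \eqref{next}. On $[t^*,2t_{n-1}]$ the gap may close, so we use two comparison fields.
\begin{itemize}
\item With the weight $\chi^n$, use $U^-$. This equals $U$ for $r\le r_-$ and $U_n$ beyond.
\item With the weight $1-\chi^n$, use $U^+$. This equals $U$ for $r\ge r_+$ and $U_{n-1}$ below.
\end{itemize}
Here $r_\pm$ belong to gap $n-1$. Put $d_0=(r-r_-)_+$ in the first case and $d_0=(r_+-r)_+$ in the second.

Before $t^*$, we have $\partial_td_0\le|u-U|+C(h)d_0/t_{n-1}$ wherever $d_0>0$. At $t^*$, we have $|U-U^\pm|\le C(h)d_0/t_{n-1}$. By Step 1, the two new functionals and $\int d_0^2/t_{n-1}^2\,dm$ therefore sum to $O(E)$ at $t^*$.

After $t^*$, all Gronwall rates are $O(1/t_{n-1})$, with absolute constants. The two fluxes in \eqref{rel} at the cut $\chi^n$ cancel, except for a negligible viscous term and
\[
\int|(\chi^n)'|\,rp\,|U^--U^+|\,dm\lesssim P_n .
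\]
Here $r\lesssim t_{n-1}$ at the cut, by ordering and \eqref{triv}. So the sum above, and the dissipation, remain $O(E+\int P_n)$.

At $t=2t_{n-1}$ the gap has reopened. The field $U$ with margins $1/100$ then satisfies $|U-U^\pm|+gd\lesssim d_0/t_{n-1}$ wherever $U$ and $U^\pm$ differ. This proves the second part of $\mathrm H_{n-1}(E')$. The first part follows from (F1).
\end{proof}

\subsection{Even $k$: the rings stay apart}

By \eqref{clear}, the hypothesis of Lemma \ref{step} holds with $t^*=2t_{n-1}$ and $h=c\sigma_n^2$, for every $n\le N$. Take $E=n^{-1/9}$ and the second choice in \eqref{omega}. Then $\omega\le K/\log n\le1$.

Since $Cq_{n-1}\le1$, \eqref{next} shows that $\mathrm H_n(n^{-1/9})$ implies $\mathrm H_{n-1}((n-1)^{-1/9})$. Starting from \eqref{triv}, we reach $n=n_0$. There, Step 1 of the last proof gives $E_{n_0}(1)\le Kn_0^{-1/9}$. Since $z_s=b$,
\begin{equation}\label{off}
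|x_{n_0}(1)|\le Kn_0^{-1/18}.
\end{equation}

\subsection{Odd $k$: the cascade}\label{odd}

We prove by downward induction on $n<N$ that there is a time $t_n^*\in[0.9t_n,1.1t_n]$ such that
\[
X_n=\frac1{m_n\sqrt{y_n}}\int_{t_n^*}^{2t_n}G_n\,dt
\]
satisfies
\begin{equation}\label{ind}
\begin{gathered}
|x_n(t_n^*)|/t_n+|x_n'(t_n^*)|\le c_1X_n\sqrt{y_n},\\
\mathrm H_n(C_0X_n),\qquad X_n\ge\max(\sigma_n,C_1\nu_n).
\end{gathered}
\end{equation}
Here $c_1$ is a small absolute constant, and $C_0,C_1$ are large absolute constants.

\underline{Step 1}: amplification. Assume \eqref{ind} for some $n>n_0$. For small $\delta>0$, put
\[
\hat t=\hat t_{n-1},\qquad t^*=t_{n-1}^*=(1-\delta)\hat t,\qquad E=\min(C_0X_n,Cq_n).
\]
By \eqref{gap}, \eqref{clear} and \eqref{triv}, Lemma \ref{step} applies with $h=c\delta^2$. Suppose that
\begin{equation}\label{need}
C_0\,\omega\le c_1 .
\end{equation}
By \eqref{ode}, \eqref{green}, \eqref{noearly} and $P_n\le G_{n-1}$,
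\[
\frac{x_n(\hat t)}{\sqrt{y_n}\,\hat t}\ge cX_n-Cc_1X_n-C\delta\frac{X_{n-1}}{q_{n-1}}-\frac Kn .
\]
By \eqref{target} and $P_{n-1}\ge0$,
\[
\frac{x_{n-1}(\hat t)}{\sqrt{y_n}\,\hat t}\le Cc_1X_n+C\delta X_{n-1}+\frac Kn .
\]
The particles keep their order, so $R_n+x_n\le R_{n-1}+x_{n-1}$. By \eqref{clear},
\[
(R_{n-1}-R_n)(\hat t)\lesssim(\sigma_n^2+\nu_n)\sqrt{y_n}\,\hat t .
\]
If $c_1$ is small and $C_1$ is large, these inequalities give
\begin{equation}\label{gain}
X_{n-1}\ge\frac c\delta\,q_{n-1}X_n .
\end{equation}

There is an absolute $\delta_0$ for which $\delta\le\delta_0$ has the following consequences.
\begin{itemize}
\item By \eqref{target} and \eqref{gain}, the first bound in \eqref{ind} holds at level $n-1$.
\item By \eqref{next}, $E'\le(C+CC_0\delta)X_{n-1}\le C_0X_{n-1}$.
\item Since $\nu_{n-1}=q_{n-1}\nu_n$, we have $X_{n-1}\ge C_1\nu_{n-1}$.
\end{itemize}

\underline{Step 2}: choice of the parameters. For $\delta=\delta_0$, use the first choice in \eqref{omega}. Fix $\varrho$ large, and then fix $\beta_{n_0}$ small. Since $E\lesssim\beta_n^{1/2}$, condition \eqref{need} then holds for every value of $X_n$.

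For $\delta=\beta_n^4$, use the second choice. Then \eqref{need} holds whenever $X_n\le X_*(\beta_n)$, for some function $0<X_*\le1$. Define
\[
\sigma_*(\beta)=\beta^4X_*(\beta).
\]
Recall that $q_{n-1}\gtrsim\beta_n^{7/2}$.
\begin{itemize}
\item If $X_n\le X_*(\beta_n)$, take $\delta=\beta_n^4$. Then \eqref{gain} gives $X_{n-1}\ge2X_n\ge\sigma_{n-1}$.
\item Otherwise take $\delta=\delta_0$. Then $X_{n-1}\ge q_{n-1}X_*(\beta_n)\ge\sigma_{n-1}$.
\end{itemize}
This completes the inductive step.

\underline{Step 3}: the first collision. Apply Step 1 at $n=N$, with $\delta=\delta_0$, $E=N^{-1/9}$ and $t_N^*=t_N$. By Lemma \ref{quiet}, the data $x_N/t_N$ and $x_N'$ at that time are $O(\sqrt{\theta_Ny_N})$. Of $G_N$ we use only that it is nonnegative. By Lemma \ref{lat}, the gap is open up to $t^*$, but now
\[
(R_{N-1}-R_N)(\hat t)\le-c\beta_N\sqrt{y_N}\,\hat t .
\]
Since $N^{-1/9}$ is much smaller than $\beta_N$, the ordering of the particles gives
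\[
X_{N-1}\ge c\,\delta_0^{-1}q_{N-1}\beta_N\gtrsim\beta_N^{3/2}.
\]
We have $\nu_{N-1}\lesssim\beta_N^2$ and $\sigma_{N-1}\le\beta_N^4$. With \eqref{target} and \eqref{next}, this proves \eqref{ind} for $n=N-1$.

\underline{Step 4}: the last ring. At $n=n_0$, apply Lemma \ref{step} with $t^*=1$ and the first choice in \eqref{omega}. The gap to the wall is open. By \eqref{ode}, \eqref{green} and \eqref{noearly},
\begin{equation}\label{on}
x_{n_0}(1)\ge cX_{n_0}\ge c\,\sigma_{n_0}.
\end{equation}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Discard finitely many $k$, keeping the parity, so that all negligible errors are as small as required. Since $n_0$ is large, the right side of \eqref{off} is less than half that of \eqref{on}.

Let $r^k(m)$ be the radius of the label $m$ at $t=1$, for the viscosity $\ep_k$. The reference radius $R_{n_0}$ does not depend on $k$, because $n_0\le j_*$. So for odd $k$, even $l$, and all sufficiently small inner radii,
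\[
\int\chi_{n_0}(r^k-r^l)\,dm\ge c\,m_{n_0}\sigma_{n_0}.
\]
As $r_0\to0$, the densities at $t=1$ converge weakly. Hence the quantile functions $r^k$ converge almost everywhere, and the inequality passes to symmetric solutions.

For radial densities of equal mass, the supremum in \eqref{sep} is at least $2\pi\int|r^k-r^l|\,dm$. This proves \eqref{sep}.

Finally, the energy bound and the continuity equation make $\rho^\ep$ Lipschitz in time in this metric, uniformly in $\ep$. Convergence in the sense of space-time distributions would therefore imply convergence at $t=1$. This contradicts \eqref{sep}.
\end{proof}

\end{document}
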